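\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bs}{\backslash}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Malnormal amalgams of special cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the hyperbolicity hypothesis from the combination theorem of
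Haglund and Wise for virtually special cube complexes, using finite quotients
of right-angled Coxeter groups built from their evenly-laced nodes.
\end{abstract}

\maketitle

\section{Introduction}

A compact nonpositively curved cube complex is {\it virtually special} when
the hyperplanes of some finite cover behave like the generators of a
right-angled Coxeter group. Its fundamental group is then residually finite
and linear over $\ZZ$ \cite{HW08}. The combination theorem of Haglund and
Wise \cite{HW12}, which underlies the work of Wise \cite{Wise} and Agol
\cite{Agol}, says that this property survives gluing along a malnormal
hyperplane, provided that the resulting group is word-hyperbolic. Shepherd
\cite[\S1]{Sh} raised the problem of proving a combination theorem without
hyperbolicity. This paper proves one.

Cutting a cube complex $X$ along disjoint, embedded, two-sided hyperplanes
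exhibits it as a graph of spaces. The {\it edge spaces} $H_e$ are these
hyperplanes, and the {\it vertex spaces} $X_v$ are the components left when
their open carriers are removed. Each end of an edge gives a local isometry
$H_e\to X_v$. Subgroups $P_1,\ldots,P_r$ of a group $G$ form a {\it malnormal
family} if $P_i\cap gP_jg^{-1}\neq1$ forces $i=j$ and $g\in P_i$. Call a
vertex $v$ {\it malnormal} if the groups $\pi_1H_e$, one for each end of an
edge at $v$, form a malnormal family in $\pi_1X_v$.

\begin{maintheorem}
Let a compact nonpositively curved cube complex $X$ be cut in this way into
virtually special vertex spaces. If every edge has at least one malnormal
endpoint, then $X$ is virtually special.
\end{maintheorem}

The theorem of \cite{HW12} is the case in which $\pi_1X$ is hyperbolic, there
is one edge, and all vertices are malnormal. The extensions of it known to us
all retain some hyperbolicity. Huang and Wise \cite{HuW} weaken malnormality
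to finite stature, but need hyperbolic vertex groups. Wise \cite{Wise},
Groves and Manning \cite{GM}, and Reyes \cite{Reyes} treat relatively
hyperbolic groups. The proof given here passes through four settings:
$$
\begin{matrix}
\text{a right-angled Coxeter group}&\longrightarrow&\text{a special cube complex}\\
(\text{Section~\ref{coxeter-section}})& &(\text{Section~\ref{special-section}})\\
 & &\downarrow\\
\text{a graph of spaces}&\longleftarrow&\text{a malnormal family}\\
(\text{Section~\ref{graph-section}})& &(\text{Section~\ref{malnormal-section}})
\end{matrix}
$$

Section~\ref{coxeter-section} uses terminology of Brenti, Reiner and
Roichman \cite{BRR}. A node of a Coxeter diagram is {\it evenly-laced} if all
labels at it are even or infinite. They show that such a generator can be
handled apart from the others: it has its own character, and its reflections
can be discarded without losing the exchange property. In a right-angled
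group every node is evenly-laced. Refining these characters repeatedly, we
build finite quotients in which generators can be removed from a path one at
a time, without changing its value. This is Theorem~\ref{tower-theorem}, the
main new tool. For free groups, quotients with a removal property of this
kind were constructed by Auinger, Bitterlich and Otto \cite{ABO}.

Section~\ref{special-section} translates this into covering spaces. It
produces {\it regular} covers in which hyperplanes meet given subcomplexes
as simply as they do in the universal cover. Connected intersections were
obtained in \cite{Sh}, in covers that need not be regular.

Section~\ref{malnormal-section} controls the hyperplanes shared by two
elevations of a malnormal subcomplex. This was done for hyperbolic groups in
\cite{HW12}. Shepherd did it in general for two subcomplexes whose groups
have trivially intersecting conjugates, and singled out the case of two
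elevations of the {\it same} subcomplex as the main obstacle to a combination
theorem.

Section~\ref{graph-section} finds covers of the vertex spaces that agree on
the edge spaces, and glues them. This overall plan is that of \cite{HW12}.

\tableofcontents

\section{The case of a right-angled Coxeter group}
\label{coxeter-section}

\subsection{Evenly-laced nodes and their walls}

Let $(C,E)$ be a right-angled Coxeter system with $E$ finite. In its
{\it diagram}, two generators are neighbors when they do not commute. Let
$\st(a)$ be the set of generators commuting with $a\in E$, and let
$\lk(a):=\st(a)\setminus\{a\}$. For $B\subseteq E$, write $C_B$ for the
subgroup generated by $B$. In this section the letters $D,M,N$ always denote
normal subgroups of finite index.

Since every node is evenly-laced, erasing the letters outside $B$ defines a
retraction $\rho_B:C\to C_B$, and $\rho_B\rho_{B'}=\rho_{B\cap B'}$. Call
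$N$ {\it retractable} if $\rho_B(N)\subseteq N$ for all $B$. In that case
\begin{equation}
\label{retract-equation}
w\in C_BN\quad\text{ if and only if }\quad w\equiv\rho_B(w)\pmod N.
\end{equation}

\begin{defn}
An {\it $a$-wall modulo $N$} is a coset $vC_{\st(a)}N$. An occurrence of $a$
in a word, preceded by the prefix $v$, is said to {\it cross} this wall. Let
$N[a]$ be the set of elements of $N$ represented by words that cross every
$a$-wall modulo $N$ an even number of times.
\end{defn}

Thus $C[a]$ is the kernel of the character $\chi_0$ that \cite[\S3.1]{BRR}
attaches to the node $s_0=a$, and $N[a]$ comes from evaluating that character
one wall at a time.

\begin{proposition}
\label{wall-prop}
The set $N[a]$ is a normal subgroup of finite index. Words congruent modulo
$N[a]$ cross each $a$-wall modulo $N$ with the same parity. If $N$ is
retractable, then so is $N[a]$, and
$$
N[a]\cap C_B=
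\begin{cases}
(N\cap C_B)[a],\text{ formed in }C_B,&\text{ if }a\in B,\\
N\cap C_B&\text{ if }a\notin B.
\end{cases}
$$
\end{proposition}
\begin{proof}
Let $\Omega$ be the set of $a$-walls, and $\omega:=C_{\st(a)}N$. Send $a$ to
$(\omega,aN)$ and every other generator $b$ to $(0,bN)$ in
$\FF_2[\Omega]\rtimes C/N$. The Coxeter relations hold because $\st(a)$ fixes
$\omega$. The first coordinate of the image of a word is the sum of the walls
it crosses, so the kernel is $N[a]$. This proves the first two assertions.

Now let $N$ be retractable. The case $a\notin B$ is clear, so let $a\in B$.
One has $\rho_B(C_{\st(a)}N)=C_{\st(a)\cap B}(N\cap C_B)$. Hence two
occurrences of $a$ that cross the same wall in a word $w$ still do so in
$\rho_B(w)$, which shows $\rho_B(N[a])\subseteq N[a]$. By the same equation,
two elements of $C_B$ lie in the same wall of $C$ modulo $N$ exactly when
they lie in the same wall of $C_B$ modulo $N\cap C_B$.
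\end{proof}

\subsection{Paths}

Fix a finite set $V$ with a right action of $C$. Say that $a$ {\it moves}
$x\in V$ if $xa\neq x$. If $a$ and $b$ commute, then $a$ moves $x$ if and only
if it moves $xb$.

\begin{defn}
A word $a_1\cdots a_r$ is a {\it path from $x$} if each $a_i$ moves
$xa_1\cdots a_{i-1}$. It is {\it closed} if it ends at $x$, and is a
{\it $B$-path} if its letters lie in $B$. The set $B$ is {\it small} if every
closed $B$-path is trivial in $C$.
\end{defn}

By the remark preceding the definition, exchanging adjacent commuting letters
turns a path into a path. For the same reason, the rule
\begin{equation}
\label{imitator-action}
(x,g)\cdot a:=
\begin{cases}
(xa,ga)&\text{ if }a\text{ moves }x,\\
(x,g)&\text{ otherwise}
\end{cases}
\end{equation}
defines an action of $C$ on $V\times C/M$. This is a form of the canonical
completion of \cite{HW08}, or of the ``imitator'' of \cite{Sh}. A word $w$
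sends $(x,g)$ to $(xw',gw')$, where $w'$ is the path from $x$ obtained by
reading $w$ and skipping each letter that fails to move the current point.

Let $D(M)$ be the set of $w\in C$ such that $\rho_B(w)$ acts trivially on
$V\times C/M$ for every $B$. It is a retractable normal subgroup of finite
index, and it acts trivially on $V$.

\begin{proposition}
\label{D-prop}
\begin{enumerate}
\item[(i)] If $u$ is a path from $x$ and $u\equiv w\pmod{D(M)}$, then
$u\equiv w'\pmod M$.
\item[(ii)] If $B$ is small, then $D(M)\cap C_B$ does not depend on $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), apply $u$ and $w$ to $(x,1)$. For (ii), suppose $w\in C_B$ acts
trivially on $V$. Then $w'$ is a closed $B$-path for every starting point, so
$w$ acts trivially on $V\times C/M$, whatever $M$ is. The same applies to
each $\rho_{B'}(w)$, which also lies in $C_B$.
\end{proof}

\subsection{A tower of subgroups}

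Fix $M$ and an integer $m\geq0$. We define subgroups $D_0,\ldots,D_m$, and a
subgroup $N_\mu$ for each function $\mu:E\to\{0,1,\ldots,m\}$. Write
$\mu\pm a$ for the function obtained by changing $\mu(a)$ by $\pm1$, and
$\{\mu\geq j\}$ for the set of generators where $\mu$ is at least $j$. For
$L\subseteq E$, let
$$
N(L,j):=N_\mu,\quad\text{ where }\mu=m\text{ on }L\text{ and }\mu=j\text{ off }L.
$$

\begin{defn}
Set $D_0:=D(M)$ and $D_{j+1}:=D(N(\emptyset,j))$, and
\begin{equation}
\label{tower-equation}
N_\mu:=\bigcap_{j=0}^{m}\rho_{\{\mu\geq j\}}^{-1}(D_j)\ \cap
\bigcap_{a\,:\,\mu(a)>0}N_{\mu-a}[a].
\end{equation}
\end{defn}

The terms with $j>\max\mu$ equal $C$. So $N(\emptyset,j)$ involves only
$D_0,\ldots,D_j$, and the recursion is well founded. By induction and
Proposition~\ref{wall-prop}, each $N_\mu$ is retractable. It lies in $D_0$,
and so acts trivially on $V$. Moreover $N_{\mu+a}\subseteq N_\mu[a]$, so that
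$N_\mu$ decreases as $\mu$ increases. In particular
\begin{equation}
\label{two-inclusions}
N(L,j+1)\subseteq D_{j+1},\qquad
N(L,j+1)\subseteq N(L,j)[c]\ \text{ for }c\notin L.
\end{equation}

\begin{proposition}
\label{stability-prop}
The group $N_\mu\cap C_B$ depends only on the restriction of $\mu$ to $B$ and
on the groups $D_j\cap C_B$.
\end{proposition}
\begin{proof}
Let $N^B_\mu$ be the subgroup of $C_B$ defined by \eqref{tower-equation} from
these data. We show $N_\mu\cap C_B=N_\mu^B$ by induction on $\sum_a\mu(a)$.
Intersect each term of \eqref{tower-equation} with $C_B$. By
Proposition~\ref{wall-prop} and induction, the terms indexed by $j$ and by
$a\in B$ become exactly the terms defining $N^B_\mu$. Each term indexed by
$a\notin B$ becomes $N^B_{\mu-a}=N^B_\mu$.
\end{proof}

Thus a congruence between words that avoid the letter $c$ remains true when
$\mu(c)$ is raised. This will let us recover precision that is lost while
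removing $c$.

\subsection{Splitting a path}

\begin{proposition}
\label{splitting-prop}
For all $U,L,I,J\subseteq E$ there is an integer $\ell\geq0$, depending only
on these sets and on the diagram, with the following property. Suppose
$0\leq j\leq m-\ell$, and let $u$ be a $U$-path from $x$ with
$$
u\in C_IC_J\,N(L,j+\ell).
$$
Then there is a path $u_1u_2$ from $x$, where $u_1$ has letters in $U\cap I$
and $u_2$ has letters in $U\cap J$, such that $u\equiv u_1u_2\pmod{N(L,j)}$.
\end{proposition}
\begin{proof}
Call $\ell$ the {\it loss}. Applying $\rho_U$, we may replace $I,J$ by their
intersections with $U$, and we do so for every pair considered below. Write
$u\equiv pq$, where $p,q$ are words in $I,J$ respectively. Congruent paths
from $x$ have the same endpoint, so reversing paths shows that the roles of
$I$ and $J$ can be exchanged.

Put $\delta:=0$ if $L\not\subseteq I\cap J$. Otherwise let
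$\delta\in\{1,2,\ldots,\infty\}$ be the distance from $L$ to
$U\setminus(I\cap J)$ in the diagram restricted to $U$. We induct first on
$|U|$ and then on $|L|$. For fixed $U$ and $L$, we treat the pairs with $I=J$
before the others, and within each of these two classes we induct on $\delta$.

\medskip\noindent
{\bf Case 1.} $\delta=0$. By symmetry there is some $c\in L\setminus I$. Let
$\ell_1$ be the loss for $(U,L\setminus\{c\},I,J)$. Let $\ell_2$ be the loss
for $(U,L,J,J)$ if $I\neq J$, and $0$ otherwise. Take $\ell=\ell_1+\ell_2$
and $j'=j+\ell_2$. Induction gives a path $u_1u_2$ of the required form with
$$
pq\equiv u_1u_2\pmod{N(L\setminus\{c\},j')}.
$$
If $I=J$, both sides avoid $c$. By Proposition~\ref{stability-prop} the
congruence then holds modulo $N(L,j')$, and we are done.

If $I\neq J$, then $p^{-1}u_1\equiv\rho_J(p^{-1}u_1)$ by
\eqref{retract-equation}. Both sides avoid $c$, so this congruence holds
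modulo $N(L,j')$. Hence the $U$-path $u_1^{-1}u$ from $xu_1$ lies in
$C_JN(L,j')$. The result for the pair $(J,J)$ replaces it by a $J$-path, as
required.

\medskip\noindent
{\bf Case 2.} $\delta=\infty$. Take $\ell=1$. Let $U'$ be the union of those
components of the diagram on $U$ that miss $L$. Then $U\setminus U'$ commutes
with $U'$ and is contained in $I\cap J$. Rearrange $u$ as a path $vv'$, where
$v$ has letters in $U'$ and $v'$ has letters in $U\setminus U'$. Applying
$\rho_{U'}$ and using \eqref{two-inclusions} gives
$$
v\equiv\rho_{U'}(p)\rho_{U'}(q)\pmod{D_{j+1}}.
$$
By Proposition~\ref{D-prop}(i) there is a path $v_1v_2$ from $x$, with
letters in $U'\cap I$ and $U'\cap J$ respectively, congruent to $v$ modulo
$N(\emptyset,j)$. As $U'$ misses $L$, Proposition~\ref{stability-prop} shows
that the congruence holds modulo $N(L,j)$. Take $u_1=v_1$ and $u_2=v_2v'$.

\medskip\noindent
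{\bf Case 3.} $0<\delta<\infty$. Choose $c\in U\setminus(I\cap J)$ at distance
$\delta$ from $L$. Then $c\notin L$, and by symmetry we may assume $c\notin I$.
Some neighbor of $c$ in $U$ has distance $\delta-1$ from $L$, and it lies
outside $\st(c)$. Therefore the result is already known, with the same $U$ and
$L$, for the pair $(\st(c),\st(c))$. If $c\in J$, so that $I\neq J$, it is
also known for the pair $(\st(c),J)$. Let $\ell_1$ bound the losses for these
pairs, and let $\ell_2$ be the loss for $(U\setminus\{c\},L,I,J)$. Put
$$
\ell:=\ell_1+\ell_2+1,\qquad N:=N(L,j+\ell_2),\qquad N':=N(L,j+\ell_1+\ell_2).
$$
It suffices to find a path $u'v_2$ from $x$ with
\begin{equation}
\label{goal}
u\equiv u'v_2\pmod N,\qquad
u'\text{ a }(U\setminus\{c\})\text{-path},\qquad v_2\text{ a }J\text{-path}.
\end{equation}
Indeed $u'$ then lies in $C_IC_JN$, and can be split by induction on $|U|$.

Follow $u$ in $V\times C/N$, with the action \eqref{imitator-action}, starting
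at $y_0=(x,1)$. Let $O$ be the orbit of $y_0$ under $C_{U\setminus\{c\}}$.
Every point of $O$ has the form $(xu',u'N)$ for a $(U\setminus\{c\})$-path
$u'$ from $x$. Call a step of $u$ {\it critical} if it enters or leaves $O$.
Only occurrences of $c$ can be critical.

We claim that two occurrences of $c$ crossing the same wall modulo $N'$ are
both critical or both not. Say they start at $y$ and $y'$. The part of $u$
leading from $y$ to $y'$ lies in $C_{\st(c)}N'$, so it is congruent modulo
$N$ to a $(U\cap\st(c))$-path. Hence $y'$ equals $yt$ or $yct$ for some
$t\in C_{U\cap\lk(c)}$. Then $\{y',y'c\}=\{y,yc\}t$, and $t$ preserves $O$.
This proves the claim.

If $y_0u\in O$, then \eqref{goal} holds with $v_2$ empty. Otherwise the number
of critical steps is odd. By the claim, some wall modulo $N'$ is crossed an
odd number of times by $u$, always at critical steps. Since
$u\equiv pq\pmod{N'[c]}$ by \eqref{two-inclusions}, the word $pq$ also crosses
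this wall. As $p$ avoids $c$, we conclude that $c\in J$ and that the wall is
$pq'C_{\st(c)}N'$ for a prefix $q'$ of $q$.

Cut $u=vv'$ just before or just after one of these critical steps, so that
$y_0v\in O$. Then $v\in pq'C_{\st(c)}N'$, and hence $v'\in C_{\st(c)}C_JN'$.
So $v'$ is congruent modulo $N$ to a path $v_1v_2$ from $xv$, with letters in
$U\cap\st(c)$ and in $J$ respectively. Any occurrences of $c$ in $v_1$ can be
commuted to its end and absorbed into $v_2$, so assume there are none. Then
$y_0vv_1\in O$. Thus $vv_1$ is congruent modulo $N$ to a
$(U\setminus\{c\})$-path $u'$ from $x$, which gives \eqref{goal}.
\end{proof}

\begin{defn}
Say that $N$ {\it splits paths} in $V$ if it acts trivially on $V$ and the
following holds for all $U,I,J\subseteq E$. Every $U$-path lying in $C_IC_JN$
is congruent modulo $N$ to a path $u_1u_2$ from the same point, where $u_1$
has letters in $U\cap I$ and $u_2$ has letters in $U\cap J$.
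\end{defn}

A {\it symmetry} of $(C,V)$ is an automorphism of the diagram together with a
compatible permutation of $V$.

\begin{theorem}
\label{tower-theorem}
To each normal subgroup $M$ of finite index in $C$ one can assign a
retractable normal subgroup $M^*$ of finite index, so that
\begin{enumerate}
\item[(a)] $M^*$ splits paths in $V$;
\item[(b)] every path lying in $M^*$ lies in $M$;
\item[(c)] if $B$ is small, then $M^*\cap C_B$ does not depend on $M$;
\item[(d)] every symmetry of $(C,V)$ preserving $M$ preserves $M^*$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $m$ be the largest of the losses in Proposition~\ref{splitting-prop}; it
does not depend on $M$. Put $M^*:=N(\emptyset,m)$, which equals $N(E,j)$ for
every $j$. Then (a) is the case $L=E$, $j=0$ of that proposition. Part (b)
holds because $M^*\subseteq D(M)$. Part (c) follows from
Propositions~\ref{D-prop}(ii) and \ref{stability-prop}. Part (d) holds because
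the construction involves no choices.
\end{proof}

\section{The case of a special cube complex}
\label{special-section}

\subsection{Hyperplanes as generators}

Apart from universal covers, which carry a tilde, cube complexes will be
compact, connected and nonpositively curved, and covers will be finite. A
hyperplane {\it crosses} a subcomplex if it is dual to one of its edges. We
refer to \cite{HW08} for the basic theory.

\begin{defn}
Call $X$ {\it special} if
\begin{enumerate}
\item[(S1)] no edge is a loop, and distinct edges at a vertex are dual to
distinct hyperplanes;
\item[(S2)] two edges at a vertex that are dual to crossing hyperplanes span a
square there.
\end{enumerate}
\end{defn}

Both conditions pass to covers. The variants of this definition in
\cite{HW08} all give the same notion of virtual specialness, by
\cite[Proposition 3.10]{HW08}.

For special $X$, let $C(X)$ be the right-angled Coxeter group generated by the
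hyperplanes, two of which commute when they cross. The {\it label}
$\lambda(u)\in C(X)$ of an edge path $u$ is the product of the hyperplanes
dual to its edges. It is invariant under homotopy fixing the endpoints, and so
gives a homomorphism $\lambda:\pi_1X\to C(X)$.

Given a local isometry $Y\to X$, label the edges of $Y$ by their images. For
a vertex $y$, let $ya$ be the other end of the edge at $y$ labelled $a$, and
let $ya=y$ if there is no such edge. This defines an action of $C(X)$ on the
vertices of $Y$. Indeed, suppose $a$ and $b$ commute. If both move $y$, the
two edges span a square. If only $a$ moves $y$, then $b$ cannot move $ya$, as
the resulting square would contain an edge labelled $b$ at $y$. The paths for
this action are exactly the edge paths of $Y$. We will apply
Theorem~\ref{tower-theorem} with $V$ the vertex set of $X$ itself.

For any local isometry $Y\to X$, fix a copy of $\wt Y$ as a convex subcomplex
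of $\wt X$, and regard $P=\pi_1Y$ as a subgroup of $G=\pi_1X$. The
{\it lifts} of $Y$ are the translates $g\wt Y$, indexed by the cosets $gP$.
Its {\it elevations} to a cover $K\bs\wt X$ are the maps
$$
(K\cap gPg^{-1})\bs g\wt Y\longrightarrow K\bs\wt X,
$$
indexed by the double cosets $KgP$. The {\it based} elevation has $g=1$. In a
regular cover, the deck group permutes the elevations transitively.

\subsection{Neat subcomplexes}

\begin{defn}
A connected, locally convex subcomplex $Y\subseteq X$ is {\it full} if
\begin{enumerate}
\item[(N1)] every edge at a vertex of $Y$ that is dual to a hyperplane
crossing $Y$ lies in $Y$.
\end{enumerate}
It is {\it neat} if, in addition,
\begin{enumerate}
\item[(N2)] distinct hyperplanes of $Y$ extend to distinct hyperplanes of $X$;
\item[(N3)] hyperplanes of $Y$ whose extensions cross in $X$ already cross in
$Y$.
\end{enumerate}
An elevation is full, or neat, if it is an embedding whose image is so.
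\end{defn}

Elevations of a full subcomplex are full. If $Y$ is neat in a special complex
$X$, and $A$ is the set of hyperplanes crossing $Y$, then $C(X)_A=C(Y)$. The
next fact is standard; see \cite{HW08,Sh}.

\begin{proposition}
\label{full-prop}
Let $Y\to X$ be a local isometry with $X$ virtually special. Then $X$ has a
regular special cover in which all elevations of $Y$ are full. Also, each
subgroup $P'$ of finite index in $P=\pi_1Y$ contains $K\cap P$ for some normal
subgroup $K$ of finite index in $\pi_1X$.
\end{proposition}
\begin{proof}
Take a special cover $X'$ and an elevation $Y'$. Through $\lambda$, the action
of $C(X')$ on the vertices of $Y'$ defines a possibly disconnected cover of
$X'$. Its vertices are pairs $(x,y)$, and an edge labelled $a$ leads to
$(xa,ya)$. The graph of the map $Y'\to X'$ is an embedded copy of $Y'$ in this
cover. Whether an edge moves the second coordinate depends only on its dual
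hyperplane, so this copy is full. Now take any regular cover of $X$ that
covers the component containing it.

For the second assertion, apply the first to $P'\bs\wt Y$. Since the based
elevation is injective, $K\cap P\subseteq P'$.
\end{proof}

\begin{proposition}
\label{neat-prop}
Let $Y$ be full in a special complex $X$, let $A$ be the set of hyperplanes
crossing $Y$, and suppose that $N\trianglelefteq C(X)_A$ splits paths in $Y$.
Let $X'$ be a cover whose group $K$ satisfies
$$
\rho_A\lambda(K)\subseteq N\qquad\text{ and }\qquad
K\cap\pi_1Y=\lambda^{-1}(N)\cap\pi_1Y.
$$
Then the based elevation $Y'$ is neat in $X'$.
\end{proposition}
\begin{proof}
Label edges of $X'$ by hyperplanes of $X$, and write $C=C(X)$. By the first
condition, paths in $X'$ with the same endpoints have the same value of
$\rho_A\lambda$ modulo $N$. By the second, paths in $Y'$ with the same initial
vertex and congruent labels have the same terminal vertex.

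Take two edges of $Y'$, labelled $a$ and $b$. Suppose first that they are dual
to the same hyperplane of $X'$. Running along it gives a $\lk(a)$-path from an
endpoint of one edge to an endpoint of the other. Any path in $Y'$ between
these two vertices therefore lies in $C_{A\cap\lk(a)}N$, and can be replaced
by a $\lk(a)$-path in $Y'$. By (S2) and local convexity, that path borders a
strip of squares in $Y'$ joining the two edges. This proves (N2).

Suppose next that the dual hyperplanes cross in $X'$. Running along one and
then the other shows that a path in $Y'$ between suitable endpoints of the two
edges lies in $C_{A\cap\lk(a)}C_{A\cap\lk(b)}N$. Split it as $u_1u_2$. Strips
of squares along $u_1$ and $u_2$ carry both edges to the vertex between $u_1$
and $u_2$. There they span a square of $Y'$, which proves (N3).
\end{proof}

\begin{corollary}
\label{neat-cor}
Let $X_1\to X$ be a regular special cover in which the elevations of finitely
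many local isometries $Y_i\to X$ are full. Let $M\trianglelefteq C(X_1)$ have
finite index and be invariant under the deck group. Then the cover
$X_2\to X_1$ with group $\lambda^{-1}(M^*)$ is regular over $X$, and all
elevations of the $Y_i$ to $X_2$ are neat. For suitable $M$, it covers any
prescribed cover of $X$.
\end{corollary}
\begin{proof}
Regularity follows from Theorem~\ref{tower-theorem}(d). Let $A$ be the set of
hyperplanes crossing an elevation $Y\subseteq X_1$, and put
$N:=M^*\cap C(X_1)_A$. An $A$-path that starts in $Y$ stays in $Y$, so $N$
splits paths in $Y$. Since $\rho_A(M^*)\subseteq N$,
Proposition~\ref{neat-prop} applies.

Finally, choose a regular cover of $X$ that covers both $X_1$ and the
prescribed cover, and let $M$ be the kernel of the action of $C(X_1)$ on its
vertices. Then $X_2$ covers it, by Theorem~\ref{tower-theorem}(b).
\end{proof}

\subsection{Far pairs}

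Fix an integer $R\geq1$, and an upper bound $n\geq1$ for the dimensions of
the complexes under consideration.

\begin{defn}
Two hyperplanes of $\wt X$ form a {\it far pair} if the number of hyperplanes
separating them is at least $R$ and at most $n(R+1)$. A far pair of $X$ is the
image of a far pair of $\wt X$; its two members may coincide.
\end{defn}

The number of separating hyperplanes is the distance between the two carriers,
so there are finitely many $\pi_1X$-orbits of far pairs. For two hyperplanes
crossing a convex subcomplex $\wt Y$, this number is the same in $\wt Y$ as in
$\wt X$. The reason is that hyperplanes which cross $\wt Y$ and each other
must cross inside $\wt Y$.

\begin{proposition}
\label{small-prop}
Let $B$ be a set of hyperplanes of a special complex $X$ that contains no far
pair. Then every closed $B$-path is null-homotopic. In particular, $B$ is
small.
\end{proposition}
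\begin{proof}
The group $\pi_1X$ is torsion-free. Lifting powers of an essential closed
$B$-path therefore gives arbitrarily distant vertices of $\wt X$ separated
only by hyperplanes lying over $B$. Take a geodesic of length $n(R+1)+1$
crossing only such hyperplanes. They are partially ordered by nesting, and an
antichain consists of pairwise crossing hyperplanes, so has size at most $n$.
Hence there is a chain of $R+2$ of them. Its two ends form a far pair.
\end{proof}

We use one separability theorem. A subgroup of $G=\pi_1X$ is {\it convex} if
it acts cocompactly on a convex subcomplex of $\wt X$.

\begin{theorem}[Shepherd \cite{Sh}]
\label{triple-theorem}
If $X$ is virtually special, then every product of three convex subgroups is
closed in the profinite topology of $G$.
\end{theorem}

\begin{proposition}
\label{triple-prop}
Let $X$ be virtually special, and let $K_0\trianglelefteq G$ have finite
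index. Let $S\leq K_0$ act cocompactly on a convex subcomplex $\wt Z$. Then
there is a subgroup $K_1\leq K_0$, normal and of finite index in $G$, with the
following property. Suppose that $a_1,a_2$ is a far pair of $\wt X$, that
$k\in K_1$, and that $a_1$ and $ka_2$ both cross $g\wt Z$. Then there is
$h\in K_0g$ with
$$
h^{-1}a_1\in Sg^{-1}a_1\qquad\text{ and }\qquad h^{-1}a_2\in Sg^{-1}ka_2.
$$
In particular, $a_1$ and $a_2$ both cross $h\wt Z$.
\end{proposition}
\begin{proof}
It suffices to treat one far pair from each orbit and intersect the resulting
subgroups. Let $S_i$ be the stabilizer of $a_i$ in $K_0$; it acts cocompactly
on the carrier of $a_i$. The set of $g$ for which $a_i$ crosses $g\wt Z$ is a
finite union of double cosets $S_ig_iS$, since there are finitely many
$S_i$-orbits of edges dual to $a_i$ and finitely many $S$-orbits of edges in
$\wt Z$. By Theorem~\ref{triple-theorem}, we can choose $K_1$ disjoint from
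each of the finitely many sets $S_1g_1Sg_2^{-1}S_2$ that does not contain $1$.

In the situation of the statement, $g\in S_1g_1S$ and $k^{-1}g\in S_2g_2S$
for some such $g_1,g_2$. Then $S_1g_1Sg_2^{-1}S_2$ contains $k$, and hence
contains $1$. So $S_1gS$ meets $S_2k^{-1}gS$, and any element $h$ of the
intersection will do.
\end{proof}

\begin{corollary}
\label{white-cor}
Let $Y_i\to X$ be finitely many local isometries with $X$ virtually special,
and let $Y_i^1\to Y_i$ be covers. There is a regular special cover $\wh X$ of
$X$ whose based elevations $\wh Y_i$ are neat and cover $Y_i^1$, and such
that any two hyperplanes of $\wh Y_i$ that extend to a far pair of $\wh X$ map
to a far pair of $Y_i^1$.
\end{corollary}
\begin{proof}
By Proposition~\ref{full-prop}, choose $K_0$ with
$K_0\cap\pi_1Y_i\subseteq\pi_1Y_i^1$ for all $i$. Choose $K_1$ satisfying
Proposition~\ref{triple-prop} for each $\wt Z=\wt Y_i$, with
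$S=K_0\cap\pi_1Y_i$. Corollary~\ref{neat-cor} gives a regular special cover
$\wh X$ with neat elevations and with group contained in $K_1$.

Two hyperplanes as in the statement are the images of hyperplanes $a_1$ and
$ka_2$ crossing $\wt Y_i$, where $a_1,a_2$ is a far pair and $k\in K_1$. Apply
Proposition~\ref{triple-prop} with $g=1$. Then $h^{-1}a_1,h^{-1}a_2$ is a far
pair of $\wt Y_i$ with the same image in $Y_i^1$ as $a_1,ka_2$.
\end{proof}

\section{The case of a malnormal family}
\label{malnormal-section}

In this section $X$ is virtually special, and $H_1,\ldots,H_r\to X$ are local
isometries whose groups $P_i$ form a malnormal family in $G=\pi_1X$. By a lift
or an elevation we mean one of any $H_i$.

\subsection{Bounded overlaps}

We recall some facts about nearest-point projection in the $1$-skeleton of
$\wt X$; see \cite[\S2]{BHS}. The projections of two vertices to a convex
subcomplex $\wt Y$ are separated by exactly those hyperplanes that separate
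the two vertices and cross $\wt Y$. Say that a convex subcomplex $\wt Z$
{\it overlaps} $\wt Y$ if its projection to $\wt Y$ has diameter at least $R$.
This happens whenever both are crossed by both members of a far pair. If
$\wt Z$ overlaps $\wt Y$ and lies at distance $s$ from it, there is an
isometrically embedded grid $[0,R]\times[0,s]$ whose bottom row lies in
$\wt Y$, whose top row lies in $\wt Z$, and whose vertices $(t,j)$ have
distance $j$ from $\wt Y$.

\begin{proposition}
\label{overlap-prop}
For all sufficiently large $R$,
\begin{enumerate}
\item[(i)] no lift overlaps a different lift;
\item[(ii)] there are convex subcomplexes $\wt Y_i\supseteq\wt H_i$, on which
$P_i$ acts cocompactly, such that every hyperplane whose carrier overlaps
$\wt H_i$ crosses $\wt Y_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K\bs\wt X$ be a regular special cover. Let $\nu$ be the total number of
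vertices in all the elevations to it, and take $R\geq\nu^2$. By (S1), a path
in $K\bs\wt X$ is determined by its initial vertex and its sequence of labels.
So if $k\in K$ carries the first vertex of one column of a grid to the first
vertex of another, it carries the one column to the other. The same holds for
rows.

For (i), take a grid between two overlapping lifts. There are $t<t'$ such that
$(t,0),(t',0)$ have the same image in the first elevation, and $(t,s),(t',s)$
have the same image in the second. Thus $k(t,0)=(t',0)$ and $k'(t,s)=(t',s)$
for elements $k,k'\in K$ lying in the groups $gP_ig^{-1}$ of the respective
lifts. But also $k(t,s)=(t',s)$, so $k=k'\neq1$. By malnormality the two lifts
are the same.

For (ii), take a grid from $\wt H_i$ to an overlapping carrier. Suppose that
$s$ is at least the number of vertices of $K\bs\wt X$. Then some $k\in K$
carries a row $j$ to a row $j'\neq j$. All rows cross the same $R$
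hyperplanes, so $k$ preserves this set of hyperplanes. The image under $k$ of
the bottom row then shows that $k\wt H_i$ overlaps $\wt H_i$. By (i) we get
$k\in P_i$, which is impossible because rows $j$ and $j'$ have different
distances from $\wt H_i$. Hence $s$ is bounded. Take for $\wt Y_i$ a large
iterated cubical neighborhood of $\wt H_i$; such neighborhoods are convex
\cite[\S4]{HW12}.
\end{proof}

\subsection{Isolating an elevation}

\begin{theorem}
\label{isolation-theorem}
Let $R$ be as in Proposition~\ref{overlap-prop}. There are covers
$H_i^1\to H_i$ with the following property. For every $i$ and every cover
$\wh H\to H_i^1$, there is a special cover $\bar X\to X$ such that
\begin{enumerate}
\item[(i)] the based elevation of $H_i$ is $\wh H$, and it is neat;
\item[(ii)] if two hyperplanes of $\wh H$ map to a far pair of $H_i^1$, then
no other elevation is crossed by both of their extensions.
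\end{enumerate}
\end{theorem}
\begin{proof}
Put $Y_i:=P_i\bs\wt Y_i$. Let $X_0=K_0\bs\wt X$ be a regular special cover in
which the elevations of all $H_i$ and all $Y_i$ are full. Choose $K_1$
satisfying Proposition~\ref{triple-prop} for each $\wt H_i$, and for one
hyperplane carrier from each orbit. Let $X_1:=K_1\bs\wt X$, and let $H_i^1$
be the based elevation of $H_i$ to $X_1$.

Now fix $i$ and $\wh H$, with group $\wh P$. Let $H^0\subseteq Y^0$ be the
based elevations of $H_i$ and $Y_i$ to $X_0$. Let $A$ be the set of
hyperplanes of $X_1$ whose images in $X_0$ cross $Y^0$. Suppose
$\alpha_1,\alpha_2$ are the images in $X_1$ of a far pair $a_1,a_2$ of
$\wt H_i$. We have two facts.
\begin{enumerate}
\item[(1)] Every elevation to $X_1$ crossed by $\alpha_1$ and $\alpha_2$ lies
over the elevation $H^0$.
\item[(2)] $\lk(\alpha_1)\cap\lk(\alpha_2)\subseteq A$.
\end{enumerate}
Indeed, such an elevation, or the carrier of a hyperplane crossing $\alpha_1$
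and $\alpha_2$, has a lift to $\wt X$ crossed by $a_1$ and $ka_2$ for some
$k\in K_1$. By Proposition~\ref{triple-prop}, a $K_0$-translate of this lift
is crossed by $a_1$ and $a_2$, and so overlaps $\wt H_i$. Thus (1) and (2)
follow from the two parts of Proposition~\ref{overlap-prop}.

By Proposition~\ref{full-prop} and Corollary~\ref{neat-cor}, choose
$M\trianglelefteq C(X_1)$ so that $K_2:=\lambda^{-1}(M^*)$ is normal in $G$
and $K_2\cap P_i\subseteq\wh P$. The based elevation $H^2$ of $H_i$ to
$X_2:=K_2\bs\wt X$ is neat. Let $b_1,b_2$ be hyperplanes of $X_2$ that cross
$H^2$ and lie over $\alpha_1,\alpha_2$. We claim that an elevation $Z$ crossed
by both of them must be $H^2$.

By (1), $Z$ lies over $H^0$, so all edges of $Z$ and of $H^2$ have labels in
$A$. Running along $b_1$ and $b_2$ gives a $\lk(\alpha_1)$-path $z_1$ and a
$\lk(\alpha_2)$-path $z_2$, both from $H^2$ to $Z$. Together with a path in
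$Z$ and a path in $H^2$, they form a closed path in $X_2$. Hence
$$
\lambda(z_1)\in C(X_1)_{A\cup\lk(\alpha_2)}\,M^*.
$$
Since $M^*$ splits paths, $z_1$ can be replaced by a path with the same
endpoints in $X_2$ whose letters lie in
$\lk(\alpha_1)\cap(A\cup\lk(\alpha_2))$. By (2) this is an $A$-path. Its image
in $X_0$ stays in $Y^0$, because $Y^0$ is full. So $H^2$ and $Z$ lie in the
same component of the preimage of $Y^0$. But $H^0\subseteq Y^0$ induces an
isomorphism of fundamental groups, so that component contains only one
component of the preimage of $H^0$. Therefore $Z=H^2$, as claimed.

Finally let $\bar X:=K_2\wh P\bs\wt X$. It covers $X_1$, so it is special. Its
based elevation is $\wh H$, since $K_2\wh P\cap P_i=\wh P$. The deck group of
the regular cover $X_2\to\bar X$ preserves $H^2$. So $H^2$ is the entire
preimage of $\wh H$, and every hyperplane of $X_2$ lying over one that crosses
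$\wh H$ crosses $H^2$. Conditions (N1)--(N3) and the claim therefore descend
from $X_2$ to $\bar X$.
\end{proof}

\begin{remark}
The claim in this proof holds in the regular cover $X_2$ for all $i$ at once.
By Proposition~\ref{small-prop}, a closed path in one elevation is then
null-homotopic if all hyperplanes dual to it cross one and the same other
elevation. In the language of \cite{HW12,Sh}, any two distinct elevations to
$X_2$ have {\it trivial wall projections} onto each other.
\end{remark}

\section{The case of a graph of spaces}
\label{graph-section}

Let $X$ be as in the Main Theorem, with at least one edge. Write
$G_v=\pi_1X_v$ and $P_e=\pi_1H_e$.

\subsection{Matching covers}

\begin{proposition}
\label{matching-prop}
There are normal subgroups $K_v'$ of finite index in $G_v$ such that
\begin{enumerate}
\item[(i)] the two ends of each edge $e$ give the same subgroup
$K_v'\cap P_e$ of $P_e$;
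\item[(ii)] each cover $K_v'\bs\wt X_v$ is special, and all elevations of edge
spaces to it are neat.
\end{enumerate}
\end{proposition}
\begin{proof}
Color the malnormal vertices black and the others white. In the middle of each
edge $e$ with two black ends, insert an auxiliary white vertex with space
$H_e$. This space is virtually special, since it has a local isometry to a
virtually special complex. It suffices to prove the proposition for the new
graph, in which every edge joins a black vertex to a white one. Take
$n=\dim X$, and take $R$ satisfying Proposition~\ref{overlap-prop} at every
black vertex.

\medskip\noindent
{\bf Step 1: preliminary covers.}
Theorem~\ref{isolation-theorem}, applied at the black vertices, gives a cover
$H_e^1$ of each edge space. Corollary~\ref{white-cor} then gives a cover
$\wh X_w$ at each white vertex $w$, with based elevations $\wh H_e$ covering
$H_e^1$. For each edge $e$, with black end $v$, let $\bar X_e\to X_v$ be the
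cover that Theorem~\ref{isolation-theorem} provides for $\wh H_e$. Let
$\bar K_e$ be its group.

If $w$ is the white end of $e$, then $\wh H_e$ is neat in both $\bar X_e$ and
$\wh X_w$. So $C(\wh H_e)$ is a standard parabolic subgroup of both
$C(\bar X_e)$ and $C(\wh X_w)$. Let
$$
\psi_e:\bar K_e\longrightarrow C(\bar X_e)\longrightarrow C(\wh H_e)
\subseteq C(\wh X_w)
$$
be the label homomorphism followed by the retraction.

Let $Z\neq\wh H_e$ be any other elevation of an edge space to $\bar X_e$, and
let $B_Z$ be the set of hyperplanes of $\wh H_e$ whose extensions cross $Z$.
By Theorem~\ref{isolation-theorem}(ii), no two members of $B_Z$ map to a far
pair of $H_e^1$. By Corollary~\ref{white-cor}, $B_Z$ contains no far pair of
$\wh X_w$. So by Proposition~\ref{small-prop},
\begin{equation}
\label{small-equation}
B_Z\text{ is small for the action of }C(\wh X_w)\text{ on the vertices of }\wh X_w.
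\end{equation}

\medskip\noindent
{\bf Step 2: the subgroups.}
For each white $w$, let $M_w\trianglelefteq C(\wh X_w)$ be a subgroup of
finite index, invariant under the deck group, to be specified in Step 3. Put
$$
K_w':=\lambda^{-1}(M_w^*)\leq\pi_1\wh X_w,
$$
and, for each edge $e$ at $w$,
$$
P_e':=K_w'\cap P_e,\qquad K_e:=\psi_e^{-1}(M_w^*)\trianglelefteq\bar K_e.
$$
By Corollary~\ref{neat-cor}, $K_w'$ is normal in $G_w$ and satisfies (ii). In
particular $P_e'$ is normal in $P_e$. The maps $\psi_e$ and $\lambda$ agree on
$\pi_1\wh H_e$, so $K_e\cap P_e=P_e'$. For black $v$, put
$$
K_v':=\bigcap_{e\text{ at }v}\ \bigcap_{g\in G_v}g^{-1}K_eg.
$$

\medskip\noindent
{\bf Step 3: the choice of $M_w$.}
Let $f$ be an edge at a black vertex $v$. The group $K_v'\cap P_f$ is the
intersection of the groups $g^{-1}K_eg\cap P_f$, where $e$ runs over the edges
at $v$ and $g$ over a finite set of coset representatives for $\bar K_e$. Let
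$Z$ be the elevation of $H_f$ to $\bar X_e$ indexed by $\bar K_egP_f$.

If $Z$ is the elevation $\wh H_e$, then $f=e$ and $g\in\bar K_eP_e$. By the
two normality statements in Step 2, $g^{-1}K_eg\cap P_f=P_f'$.

Otherwise, let $w$ be the white end of $e$, and let
$p\in g^{-1}\bar K_eg\cap P_f$. The element $gpg^{-1}$ is freely homotopic in
$\bar X_e$ to a closed path in $Z$. So $\psi_e(gpg^{-1})$ is conjugate to an
element of $C(\wh X_w)_{B_Z}$. By \eqref{small-equation} and
Theorem~\ref{tower-theorem}(c), whether this element lies in $M_w^*$ does not
depend on $M_w$. Hence $g^{-1}K_eg\cap P_f$ does not depend on $M_w$.

Consequently $K_v'\cap P_f=P_f'\cap Q_f$, where $Q_f$ is a subgroup of finite
index in $P_f$ that is independent of all the $M_w$. By
Proposition~\ref{full-prop} and Corollary~\ref{neat-cor}, we can now choose
the $M_w$ so that $P_f'\subseteq Q_f$ for every $f$. This gives (i).

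It remains to check (ii) at a black vertex $v$. The cover is special because
it covers $\bar X_e$ for each $e$ at $v$. The subgroup
$N:=M_w^*\cap C(\wh H_e)$ splits paths in $\wh H_e$, as in the proof of
Corollary~\ref{neat-cor}. Since $K_v'\subseteq K_e$ and $K_v'\cap P_e=P_e'$,
Proposition~\ref{neat-prop} applies to $\wh H_e\subseteq\bar X_e$. So the
based elevation of $H_e$ is neat, and by regularity so are the others.
\end{proof}

\subsection{Gluing}

The remaining step is close to the criteria for graphs of special cube
complexes in \cite{HuW}. We derive it from a theorem of Hrushovski \cite{Hr}:
every finite simple graph $\Delta_0$ is an induced subgraph of a finite simple
graph $\Delta$ such that each isomorphism between induced subgraphs of
$\Delta_0$ extends to an automorphism of $\Delta$.

\begin{proposition}
\label{gluing-prop}
Suppose that $X'$ is cut along disjoint, embedded, two-sided hyperplanes into
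special vertex spaces, and that every attaching map is an embedding with neat
image. Then $X'$ is virtually special.
\end{proposition}
\begin{proof}
After passing to a double cover if necessary, the underlying graph has no
loops. Let $\Delta_0$ be the disjoint union of the crossing graphs of the
hyperplanes of the vertex spaces. Orient each edge $e$, say from $v$ to $w$.
By (N2) and (N3), it defines an isomorphism between induced subgraphs of
$\Delta_0$, from the hyperplanes of $X_v'$ crossing the edge space to those of
$X_w'$ crossing it. Extend this to $\phi_e\in\Aut(\Delta)$.

Form the cover of the underlying graph with vertices $(v,\gamma)$, for
$\gamma\in\Aut(\Delta)$, in which $e$ joins $(v,\gamma)$ to
$(w,\gamma\phi_e^{-1})$. Let $X''$ be a component of the corresponding cover
of $X'$. Give a hyperplane $a$ of the vertex space at $(v,\gamma)$ the
{\it color} $\gamma(a)$. Colors agree across edge spaces, so every hyperplane
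of $X''$ other than the edge spaces has a color. Crossing hyperplanes have
adjacent colors. Within one vertex space, distinct hyperplanes have distinct
colors, and hyperplanes with adjacent colors cross.

Consider the edges at a vertex $x$ of $X''$. Those in the vertex space of $x$
are dual to hyperplanes of distinct colors. The others are dual to distinct
edge spaces, because the attaching maps are injective and the graph has no
loops. This gives (S1).

Now take two edges at $x$ dual to crossing hyperplanes. If both lie in the
vertex space, their colors are adjacent, so their hyperplanes cross in that
vertex space, and they span a square. Otherwise exactly one of them is dual to
an edge space $H$, since edge spaces do not cross each other. The other edge
then has the color of a hyperplane of the vertex space that crosses the image
of $H$, and so is dual to that hyperplane. By (N1) it lies in the image of
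$H$, and the two edges span a square of $H\times[0,1]$. This gives (S2).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take the subgroups $K_v'$ of Proposition~\ref{matching-prop}. By part (i),
$\pi_1X$ maps onto the fundamental group of a finite graph of finite groups
with vertex groups $G_v/K_v'$. That group has a free normal subgroup of finite
index \cite[\S II.2.6]{Serre}. Its preimage defines a finite cover $X'$ of $X$
whose vertex spaces are copies of the $K_v'\bs\wt X_v$, and whose attaching
maps are elevations of those of $X$. By part (ii) and
Proposition~\ref{gluing-prop}, $X'$ is virtually special, and hence so is $X$.
\end{proof}

\subsection{The theorem of Haglund and Wise revisited}

\begin{corollary}
Let $H$ be an embedded two-sided hyperplane of a compact nonpositively curved
cube complex $X$, with $\pi_1H$ malnormal in $\pi_1X$. If each component of
the complement of the open carrier of $H$ is virtually special, then so is
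$X$.
\end{corollary}
\begin{proof}
Distinct edges of the Bass--Serre tree have trivially intersecting
stabilizers, so every vertex is malnormal.
\end{proof}

\begin{example}
Let $X_1$ be the Salvetti complex of the right-angled Artin group
$$
G_1=\langle a,b,c,d: [a,b]=[b,c]=[c,d]=1\rangle.
$$
Let $P\neq1$ be a finitely generated malnormal subgroup of the free group
$F=\langle a,d\rangle$ that contains no conjugate of a nontrivial power of $a$
or $d$. No generator commutes with both $a$ and $d$, so the centralizer of
each nontrivial element of $P$ lies in $F$. Since $F$ is a retract of $G_1$,
it follows that $P$ is malnormal in $G_1$. The Stallings graph $H$ of $P$ maps
to $X_1$ by a local isometry.

Given any local isometry from $H$ to any virtually special complex $X_2$, the
Main Theorem shows that $X_1\cup(H\times[0,1])\cup X_2$ is virtually special.
In particular $G_1*_P\pi_1X_2$ is linear over $\ZZ$. If $X_2$ is another copy
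of $X_1$, neither vertex group is hyperbolic. Nor is the amalgam hyperbolic
relative to proper subgroups: a chain of copies of $\ZZ^2$ forces each vertex
group into a peripheral subgroup, and the two share the infinite group $P$.
\end{example}

Some hypothesis on the edge groups is needed, since there are nonpositively
curved graphs of graphs whose fundamental groups are not residually finite
\cite{WiseCSC}. We leave two questions open. The first asks for the full
non-hyperbolic analogue of \cite{HuW}, and the second is a conjecture from
\cite{Sh}.

\begin{question}
Can malnormality in the Main Theorem be weakened to finite stature?
\end{question}

\begin{question}
Does a virtually special group {\it command} every malnormal family of convex
subgroups $P_i$? That is, does {\it every} choice of sufficiently deep normal
subgroups of finite index in the $P_i$ arise by intersecting with a normal
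subgroup of finite index? Proposition~\ref{matching-prop} realizes only
subgroups that come from Theorem~\ref{tower-theorem}.
\end{question}

\end{document}
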